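\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Pow}{\mathsf{P}}
\newcommand{\X}{\mathtt{X}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\UB}{\mathrm{UB}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\sat}{\Vdash^{1}}

\title[Disjunctive bases and the Borel gap]{Disjunctive Bases and the Borel Gap:\\
Every Borel Regular Tree Language Is Weakly Definable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a regular language of infinite trees is Borel if and only if it is definable in weak monadic second-order logic. This confirms the gap conjecture that goes back to Skurczy\'nski, which was known for deterministic, game and B\"uchi automata. It follows that every Borel regular language has finite Borel rank, and that it is decidable whether a regular language is Borel.

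We obtain the gap as a theorem about all coalgebraic $\mu$-calculi that admit a disjunctive basis, among them the standard and the graded $\mu$-calculus. The proof combines dividing covers with a variant of Safra's construction that keeps counters bounded.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two ways of measuring the complexity of a property of infinite trees, one logical and one topological. On the logical side there are the \emph{regular} languages. These are defined by monadic second-order logic, or equivalently by parity automata or the $\mu$-calculus~\cite{Rab69,MS95}. Among them are the \emph{weakly definable} languages, for which quantification over finite sets suffices~\cite{Rab70,MSS86}. On the topological side there is the Borel hierarchy. A weakly definable language is Borel of finite rank, and Skurczy\'nski~\cite{Sku93} showed that these ranks are unbounded. The \emph{gap conjecture}, which goes back to his paper, says that no other regular language is Borel.

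The conjecture has been confirmed for several restricted classes. Niwi\'nski and Walukiewicz~\cite{NW03} treated deterministic automata, and Facchini, Murlak and Skrzypczak~\cite{FMS16} treated game automata. Skrzypczak and Walukiewicz~\cite{SW16} proved it for B\"uchi automata, for which weak definability had been shown decidable in~\cite{CKLV13}. The second level of the Borel hierarchy is characterized in~\cite{CMS17}. Deciding whether an arbitrary regular language is Borel is listed as an open problem in the recent paper of Niwi\'nski, Parys and Skrzypczak~\cite{NPS26}. We settle both the conjecture and the decision problem.

\begin{thm}\label{t:main}
The following are equivalent for a regular language $\mathcal L$ of infinite binary trees:
\begin{enumerate}
\item $\mathcal L$ is Borel;
\item $\mathcal L$ is Borel of finite rank;
\item $\mathcal L$ is definable in weak monadic second-order logic.
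\end{enumerate}
Given a parity automaton for $\mathcal L$, it is decidable whether these conditions hold.
\end{thm}

To go beyond binary trees we use the notion of a disjunctive basis, studied by Enqvist and Venema~\cite{EV19} as a generalization of the disjunctive formulas of Janin and Walukiewicz~\cite{JW95}. Its key idea is that, after passing to a cover of a model, a disjunctive automaton needs to send at most one state to each point. We use this in two ways. It lets us describe one step of many runs at once by finite data, whatever the type of the models. It also means that acceptance has to be checked along a single trace on each branch. Accordingly we prove the gap for every coalgebraic $\mu$-calculus with a disjunctive basis (Theorem~\ref{t:gap}).

The single trace fits our choice of topological obstacle. Earlier gap theorems reduce well-foundedness to the language or to its complement. We use instead the classical fact that no Borel set separates the well-founded trees from the trees with \emph{exactly one} infinite branch. That branch will select one run of the automaton among infinitely many candidates.

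Several other ingredients have precedents. The modes of Section~\ref{s:bounded} extend to arbitrary priorities the distinction between a trunk and a reach used in~\cite{SW16,NPS26}, and the method of a finite game with two outcomes also comes from these papers. Hierarchical counters were brought to index problems by Colcombet and L\"oding~\cite{CL08}. Deriving a bound on counters from the finite memory of a winning strategy is an idea of Boja\'nczyk~\cite{Boj15}. The known difficulty with this approach is to merge runs while respecting both a parity condition and a bound on counters; see~\cite{FHKS15}. We overcome it in Section~\ref{s:routing} by a modification of Safra's construction~\cite{Saf88}. Section~\ref{s:game} presents the game, and Section~\ref{s:gap} derives the gap theorem.

\section{Preliminaries}

\subsection{One-step logic and automata}

We work in the setting of~\cite{EV19}. Fix a set functor $\T$, a set $\Lambda$ of monotone predicate liftings for $\T$ that is closed under duals, and a finite set $\X$ of proposition letters. A \emph{model} $\bS=(S,\sigma,V)$ consists of maps $\sigma:S\to\T S$ and $V:S\to\Pow\X$.

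A \emph{one-step formula} over a set $A$ is a lattice combination of formulas $\heartsuit_\lambda(\pi_1,\dots,\pi_n)$, where $\lambda\in\Lambda$ and the $\pi_i$ are lattice terms over $A$. It is evaluated in triples $(S,\xi,m)$ with $\xi\in\T S$ and a \emph{marking} $m:S\to\Pow A$. Truth is monotone in $m$. For every map $g:S'\to S$ and every $\xi'\in\T S'$ we have
\begin{equation}\label{e:inv}
S',\xi',m\circ g\sat\alpha\quad\text{iff}\quad S,\T g(\xi'),m\sat\alpha .
\end{equation}

An \emph{automaton} $\bA=(A,\Theta,\Omega,a_I)$ has a finite set $A$ of states, a one-step formula $\Theta(a,c)$ over $A$ for each $a\in A$ and $c\subseteq\X$, a priority map $\Omega:A\to\omega$, and an initial state $a_I$. At position $(a,s)$ of the acceptance game, $\exists$ picks a marking $m$ with $S,\sigma(s),m\sat\Theta(a,V(s))$. Then $\forall$ picks a position $(a',s')$ with $a'\in m(s')$. A player who is stuck loses. An infinite sequence of states is \emph{rejecting} if its largest recurring priority is odd, and $\exists$ wins the infinite matches that are not rejecting. The automaton \emph{accepts} $(\bS,s)$ if $\exists$ wins from $(a_I,s)$.

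An automaton is \emph{B\"uchi} if its priorities lie in $\{1,2\}$, and \emph{co-B\"uchi} if they lie in $\{0,1\}$. Draw an edge from $a$ to $a'$ if $a'$ occurs in some $\Theta(a,c)$. The automaton is \emph{weak} if $\Omega$ is constant on each strongly connected component of this graph.

Automata and formulas of the coalgebraic $\mu$-calculus are effectively equivalent~\cite{FLV10}. An automaton is complemented by dualizing its one-step formulas and adding $1$ to its priorities. In particular, the complement of a co-B\"uchi automaton is B\"uchi.

\subsection{Disjunctive formulas}

A \emph{cover} of $(S,\xi)$ is a pair $(S',\xi')$ with a map $g:S'\to S$ such that $\T g(\xi')=\xi$.

\begin{definition}[\cite{EV19}]
A one-step formula $\alpha$ is \emph{disjunctive} if, whenever $S,\xi,m\sat\alpha$, there are a cover $g:(S',\xi')\to(S,\xi)$ and a marking $m'$ of $S'$ such that
\begin{equation}\label{e:div}
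S',\xi',m'\sat\alpha,\qquad m'(s')\subseteq m(g(s'))\ \text{ and }\ |m'(s')|\le1\ \text{ for all }s'\in S'.
\end{equation}
An automaton is disjunctive if all its formulas $\Theta(a,c)$ are.
\end{definition}

A \emph{disjunctive basis} for $\Lambda$ is a family of disjunctive formulas that provides normal forms for all one-step formulas. We use it only through the following consequence.

\begin{fact}[Simulation~{\cite[Section~4]{EV19}}]\label{f:sim}
If $\Lambda$ has a disjunctive basis, then every automaton can be transformed into an equivalent disjunctive automaton. If the given automaton is B\"uchi, the new one can be taken to be B\"uchi.
\end{fact}

The second sentence comes from the construction in~\cite{EV19}. The new automaton takes its priorities from an arbitrary deterministic parity automaton for the streams of relations that contain no rejecting trace. For a B\"uchi automaton, the breakpoint construction~\cite{MH84} gives such a stream automaton with priorities in $\{1,2\}$.

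\begin{prop}\label{p:joint}
Let $\alpha_1,\dots,\alpha_n$ be disjunctive, and let $S,\xi,m_i\sat\alpha_i$ for all $i$. Then a single cover of $(S,\xi)$ carries markings $m'_1,\dots,m'_n$ such that~\eqref{e:div} holds for each $\alpha_i,m_i,m'_i$.
\end{prop}

\begin{proof}
Treat the formulas one at a time. At each step, pull all other markings back along the new covering map. By~\eqref{e:inv} they still satisfy their formulas, and pulling back preserves the last two conditions of~\eqref{e:div}.
\end{proof}

\subsection{Trees and Borel sets}

An \emph{alphabet} $\Sigma$ is a finite set of triples $(c,Y,\xi)$, where $c\subseteq\X$, $Y$ is a finite set and $\xi\in\T Y$. In a \emph{$\Sigma$-tree} each node $v$ carries a letter $(c,Y,\xi)$ and has one child $vy$ for each $y\in Y$. We view it as a model, pointed at the root, with $V(v)=c$ and $\sigma(v)=\T(y\mapsto vy)(\xi)$. The $\Sigma$-trees form a compact metric space $\Tr(\Sigma)$, in which two trees are close if they agree up to a large depth. We write $\|\bA\|_\Sigma$ for the set of $\Sigma$-trees accepted by $\bA$, and similarly for formulas.

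A \emph{tree on $\omega$} is a nonempty prefix-closed set $U\subseteq\omega^*$. These trees form a closed subspace of $2^{\omega^*}$. Let $\WF$ be the set of those with no infinite branch, and $\UB$ the set of those with exactly one.

We say that a word \emph{extends} each of its prefixes, itself included. The \emph{Kleene--Brouwer order} on $\omega^*$ is the linear order given by $u\prec v$ if $u$ properly extends $v$, or $u$ is smaller than $v$ at the first place where they differ. It well-orders every tree in $\WF$. The following fact is classical; see~\cite{Kec95}.

\begin{fact}\label{f:insep}
No Borel set contains one of $\WF$ and $\UB$ and is disjoint from the other.
\end{fact}

\begin{proof}
Suppose that $H$ is Borel, contains $\UB$ and is disjoint from $\WF$. Every Borel set $Z\subseteq2^\omega$ is the injective projection of a closed subset of $2^\omega\times\omega^\omega$. Taking sections of the tree of that closed set gives a continuous map that sends $Z$ into $\UB$ and its complement into $\WF$. So every Borel set is a continuous preimage of $H$, which contradicts the strictness of the Borel hierarchy.
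\end{proof}

\subsection{Graph games}

We use the B\"uchi--Landweber theorem~\cite{BL69}. In a two-player game on a finite graph with an $\omega$-regular winning condition, one of the players has a finite-memory winning strategy. The winner and such a strategy can be computed.

\section{Bounded automata}\label{s:bounded}

In this section we approximate an automaton from above by co-B\"uchi automata. Fix $\bA$ and a number $d$ such that all priorities are at most $D:=2d+1$. If $\bA$ is B\"uchi, take $d=1$.

\begin{definition}
An \emph{event} is a number in $\{0,\dots,D\}$. The \emph{type} of an infinite sequence of events is the largest event that recurs. The sequence is \emph{odd} if its type is odd, and \emph{divergent} if its type is even and positive. A finite or infinite sequence is \emph{$N$-bounded} if, for each positive even $f$, every factor without events larger than $f$ contains at most $N$ events $f$.
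\end{definition}

An $N$-bounded sequence is not divergent. So it is odd exactly when it contains infinitely many odd events.

\begin{definition}
A \emph{mode} is a number $k\in\{0,\dots,d\}$. Let $a'$ be a state of priority $p$. The \emph{moves} from mode $k$ to $a'$ are as follows.
\begin{itemize}
\item If $p>2k$, there is a single \emph{forced} move. Its new mode is $\lfloor p/2\rfloor$. Its event is $p$ if $p$ is odd, and $0$ otherwise.
\item If $p\le2k$, there is a \emph{waiting} move, with new mode $k$ and event $0$. If moreover $k>0$, there is also a \emph{descent}, with new mode $k-1$ and event $2k$.
\end{itemize}
\end{definition}

Thus mode $k$ ignores all priorities up to $2k$. Only descents lower the mode, and only descents produce positive even events.

\begin{prop}\label{p:modes}
Consider an infinite sequence of states, together with consecutive moves to these states.
\begin{enumerate}
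\item If the events are odd, then the sequence of states is rejecting.
\item Suppose that the sequence of states is rejecting, and that there is no time after which a descent is always available but never taken. Then the events are odd.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let the type be $2i+1$. Then priority $2i+1$ recurs, and so does mode $i$. Returning to mode $i$ from a larger mode takes an event at least $2i+2$, so the mode is eventually always at most $i$. From then on no priority above $2i+1$ occurs, since it would force a mode above $i$.

(2) Let $2i+1$ be the largest recurring priority, and consider a time after which no larger one occurs. In a mode above $i$ a descent is then available at every step, so it is eventually taken. Hence the mode drops to at most $i$, and it stays there. From then on every occurrence of priority $2i+1$ produces the event $2i+1$, and no larger event occurs.
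\end{proof}

\begin{definition}
The \emph{$N$-bounded game} of $\bA$ is the acceptance game with the following changes. The match starts in mode $d$. Whenever $\forall$ picks $(a',s')$, he also picks a move from the current mode to $a'$, and he must keep the sequence of events $N$-bounded. He wins an infinite match if its events are odd, and otherwise $\exists$ wins it.
\end{definition}

\begin{prop}\label{p:bounded}
There is a co-B\"uchi automaton $\bA_N$ that accepts exactly the pointed models on which $\exists$ wins the $N$-bounded game. It accepts every pointed model that $\bA$ accepts. If $\bA$ is B\"uchi, then $\bA_N$ is weak.
\end{prop}

\begin{proof}
A state of $\bA_N$ stores a state $a$ of $\bA$, a mode, the last event, and one counter for each positive even $f$. The counter holds the number, at most $N$, of events $f$ since the last larger event. The priority is $1$ if the last event is odd, and $0$ otherwise. The transition formula is obtained from $\Theta(a,c)$ by replacing each $a'$ with the conjunction of the states reached by the permitted moves to $a'$.

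An admissible marking for $\bA$ gives one for $\bA_N$, by replacing each $a'$ with all these states. Conversely, an admissible marking for $\bA_N$ gives one for $\bA$, by marking a point with $a'$ when it carries all these states. These translations transfer winning strategies between the two games.

By Proposition~\ref{p:modes}(1), a winning strategy for $\exists$ in the acceptance game of $\bA$ also wins the $N$-bounded game.

If $\bA$ is B\"uchi, no event exceeds $2$ and the counter is never reset. Hence a closed walk in $\bA_N$ contains no descent, and the mode is constant on it. Its events are all $1$ if that mode is $0$, and all $0$ if that mode is $1$. So $\bA_N$ is weak.
\end{proof}

\section{Routing with bounded width}\label{s:routing}

Many matches of the bounded game can reach the same point of a model, with different counter values. We want to serve all of them with a number of representatives that does not depend on $N$. Safra's construction merges a younger run into an older one. However, the surviving run may then absorb one newcomer after another, and its counters can grow without bound. Our remedy is to admit an absorbed run to the older group only as a \emph{guest}, which cannot absorb further runs on behalf of that group. This section is purely combinatorial.

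\subsection{The procedure}

Fix a finite set $P$ of \emph{sorts} and a set $E\subseteq\{1,\dots,D\}$ of \emph{levels}.

\begin{definition}
A \emph{record} consists of a sort and one \emph{entry} for each level $f\in E$.
\begin{itemize}
\item For even $f$ the entry is a number $n_f\in\omega$. Its \emph{height} is $n_f$, and it is \emph{blank} if $n_f=0$.
\item For odd $f$ the entry is a word $w_f\in\omega^*$ with a status, \emph{settled} or \emph{guest}. Its height is $-2|w_f|$ if settled, and $1-2|w_f|$ if guest. It is blank if it is the empty word, settled.
\end{itemize}
For $g\in E$, let $h_g(r)$ be the tuple of the heights of the entries of $r$ at levels $\ge g$, starting with the largest level. These tuples are compared lexicographically.
\end{definition}

The procedure maintains a finite set $R_t$ of records at each time $t$. The set $R_0$ consists of one record, all of whose entries are blank. The input of round $t$ is a finite set of \emph{offers} $(r,p,e)$, with a \emph{source} $r\in R_t$, a sort $p$ and an event $e$. The input may depend on everything that has happened so far.

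During the round, each offer has a \emph{working record} and a \emph{sponsor}, which is again an offer. Initially each offer is its own sponsor. The working record of $(r,p,e)$ is initially $r$, with these changes:
\begin{itemize}
\item the sort becomes $p$, and all entries at levels below $e$ become blank;
\item if $e\in E$ is even, then $n_e$ is increased by $1$;
\item if $e\in E$ is odd, then the letter $t+1$ is appended to $w_e$, and its status becomes settled.
\end{itemize}

The levels $f\in E$ are now processed in decreasing order. Two offers are \emph{similar} at $f$ if their working records have the same sort and the same entries above $f$. When we say that $x$ \emph{boards} $y$ at $f$, we mean that $x$ takes over the current sponsor of $y$ and that the entries of $x$ below $f$ become blank. At each level the rules below are applied, in some fixed order, until none applies.

For even $f$ there is one rule.
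\begin{itemize}
\item[(C)] If $x,y$ are similar and $n_f(x)>n_f(y)+1$, then $x$ boards $y$ and $n_f(x)$ becomes $n_f(y)+1$.
\end{itemize}

For odd $f$, call an offer a \emph{member} of a word $v$ if its word $w_f$ properly extends $v$, or equals $v$ and is settled. A word is \emph{active} if it currently has a member. There are three rules.
\begin{itemize}
\item[(B)] If $x,y$ are similar, $y$ is a member of $v$, and $v\prec w_f(x)$, then $x$ boards $y$ and its entry becomes $(v,\text{guest})$.
\item[(P)] If $x,y$ are similar and their words are $uj$ and $ui$, where $i<j$ are letters and both words are inactive, then the word of $x$ becomes $ui$.
\item[(F)] If $v$ is nonempty and active, and no offer has the word $v$, then the entry of every member of $v$ becomes $(v,\text{settled})$. We say that $v$ \emph{flashes}.
\end{itemize}
Both offers in (P) are guests, since a settled offer makes its word active.

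The rules terminate. Rule (C) decreases a number. No odd rule enlarges the finite set of prefixes of the words in use, and (F) makes it smaller. Rules (B) and (P) decrease a word with respect to $\prec$ inside this set.

The final working record of an offer is its \emph{destination}, and $R_{t+1}$ is the set of all destinations. An offer always has the same sort as its sponsor.

\begin{definition}
A \emph{thread} is a sequence of offers in rounds $0,1,2,\dots$, where the source of each offer is the destination of the previous one. A \emph{link} from $r\in R_t$ to $r'\in R_{t+1}$ with event $e$ is given by an offer that has destination $r'$ and final sponsor $(r,p,e)$.
\end{definition}

Threads will be the runs that have to be served, and paths of links will be their representatives.

\subsection{Width, heights and traps}

\begin{prop}\label{p:size}
There is a number $L$, computable from $|P|$ and $D$, such that every $R_t$ has at most $L$ records and every word in these records has length at most $L$.
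\end{prop}

\begin{proof}
Suppose that there are at most $K$ similarity classes at level $f$. For the largest level we can take $K=|P|$. Processing $f$ changes no entry above $f$. It therefore suffices to bound, in terms of $K$, the number of entries at $f$ and the lengths of their words once no rule applies. For even $f$, each class has at most two values $n_f$.

Let $f$ be odd. If $ui$ and $uj$ are active and $i<j$, then by (B) no member of $uj$ is similar to a member of $ui$. So each word has at most $K$ active children.

Next, let $v_1,\dots,v_n$ be the nonempty prefixes of an active word, in order of length. They are all active, so by (F) there is an offer $x_i$ with word $v_i$ for each $i$. If $j\ge i+2$, then $x_j$ is a member of $v_{i+1}$, and $v_{i+1}\prec v_i$. By (B), $x_i$ and $x_j$ are not similar. Hence $n\le2K$, and the number of active words is bounded in terms of $K$.

Finally, an inactive word in use is a child of an active word. By (P), each class uses at most one inactive child of each word.
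\end{proof}

\begin{prop}\label{p:height}
\leavevmode
\begin{enumerate}
\item Along a thread, each number $n_f$ is at most the number of events $f$ in the thread since its last event larger than $f$.
\item Let $x$ be an offer with destination $r'$ and final sponsor $(r,p,e)$. Let $g\in E$, where either $g>e$, or $g=e$ and $g$ is even. Then $h_g(r)\le h_g(r')$. The inequality is strict if $g=e$. It is also strict if $E=\{g\}$ and $x$ is not its own sponsor.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds because no rule increases a number $n_f$.

For (2), we show that the statement holds throughout the round, for the working record and the current sponsor of every offer. It holds initially. Rules (P) and (F) keep the sponsor and do not decrease any height.

Suppose that $x$ boards $y$ at $f$. Afterwards the two offers have the same sponsor and the same entries above $f$, so for $g>f$ the statement passes from $y$ to $x$. The new height of $x$ at $f$ is strictly greater than that of $y$. This is clear for (C). In (B), the height of $x$ becomes $1-2|v|$, while that of $y$ is at most $-2|v|$.

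Now let $g\le f$ satisfy the hypothesis of (2) for the sponsor $(r,p,e)$ of $y$. Then $f$ satisfies it too, so $h_f(r)\le h_f(y)<h_f(x)$. Hence $h_g(r)<h_g(x)$. This also proves the last assertion, since an offer that is not its own sponsor has boarded.
\end{proof}

\begin{definition}
A \emph{trap} at an odd level $f$ is a sequence of nonempty sets $Z_t\subseteq R_t$, for $t\ge t_0$, with two properties. Every link into $Z_{t+1}$ starts in $Z_t$ and has an event at most $f$. Every infinite path of links through the sets $Z_t$ has type $f$.
\end{definition}

\begin{prop}\label{p:trap}
If some infinite thread has an odd type $e\in E$, then there is a trap.
\end{prop}

\begin{proof}
Let $f$ be the largest level above $e$ at which the thread boards infinitely often, and let $f=e$ if there is no such level. The entry of the thread at $f$ is made blank only finitely often. If $f$ were even, then $n_f$ would eventually never increase, but would decrease at each boarding. So $f$ is odd. The thread has infinitely many events $f$ or boards infinitely often at $f$, so its word $w_f$ changes infinitely often.

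From now on, all words are those at level $f$. By Proposition~\ref{p:size} their length is at most $L+1$, even in the middle of a round. Let $v$ be the longest word that the word of the thread extends at all sufficiently late moments, including the moments between applications of rules.

\smallskip\noindent\textsc{Claim.} \emph{Infinitely often, $v$ flashes while the thread is a member of it.}

\smallskip\noindent\textsc{Proof of Claim.}
Suppose not. As the word of the thread keeps changing, at some late moment it extends $vi$ for a letter $i$. Rule (B) cannot take it back to $v$, because $v\not\prec w$ whenever $w$ extends $v$. Rule (P) preserves length, and by assumption (F) does not take it to $v$. So the word properly extends $v$ from then on. The letter following $v$ is unchanged by events and flashes, and (B) and (P) can only decrease it. That letter is therefore eventually constant, contradicting the choice of $v$. \hfill$\blacktriangleleft$

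\smallskip
In particular, $v$ is nonempty. After a late flash of $v$ the thread remains a member of $v$ forever, since neither (B) nor (P) turns an extension of $v$ into $(v,\text{guest})$. Choose $t_0$ after this flash. Then $v$ is active at all moments of all rounds $t\ge t_0$, and its letters are at most $t_0$. Let $Z_t$ be the set of records in $R_t$ whose word extends $v$. It is nonempty because of the thread.

In each round $t\ge t_0$, from the moment when the processing of level $f$ begins, every offer $x$ with current sponsor $(r,p,e')$ satisfies:
\begin{enumerate}
\item[(i)] if $w_f(x)$ extends $v$, then $w_f(r)$ extends $v$ and $e'\le f$;
\item[(ii)] if $w_f(x)$ properly extends $v$, then $e'=f$ or $w_f(r)$ properly extends $v$.
\end{enumerate}
Indeed, at that moment an offer with a nonempty word has not boarded, and its event is at most $f$. Its word is $w_f(r)$, followed by the letter $t+1$ if its event is $f$. This letter does not occur in $v$, so (i) and (ii) hold. Each later step preserves them:
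\begin{itemize}
\item In (B), $x$ takes the sponsor of an offer whose word extends the new word of $x$.
\item In (P), the new word is inactive and hence differs from $v$. If it extends $v$, then both the old and the new word properly extend $v$.
\item Rule (F) only shortens words.
\item Boarding at a lower level copies the sponsor of an offer with the same entry at $f$.
\end{itemize}
By (i), every link into $Z_{t+1}$ starts in $Z_t$ and has an event at most $f$.

Consider a round $t\ge t_0$ in which $v$ flashes. Just before the flash no offer has the word $v$. So all offers whose word extends $v$ satisfy the conclusion of (ii). After the flash no word properly extends $v$, and no rule can create such a word. An offer that acquires the word $v$ later in the round does so by boarding a member of $v$. It follows that all records in $Z_{t+1}$ have the word $v$, and that every link into $Z_{t+1}$ has event $f$ or starts at a record whose word properly extends $v$.

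Now take a path of links through the sets $Z_t$, and two rounds $t<t'$ in which $v$ flashes. Suppose that the path has no event $f$ in rounds $t+1,\dots,t'$. Then its word at time $t'$ properly extends $v$. Applying (ii) backwards, so does its word at time $t+1$. But that word is $v$. So the path has infinitely many events $f$, and its type is $f$.
\end{proof}

\subsection{Pebbling a flow}

We need a second application of the procedure, in which no bound on the counters is given.

\begin{definition}
A \emph{flow} is a forest with finite sets $V_0,V_1,\dots$ of vertices. Each vertex has a sort in $P$, and all vertices in $V_0$ have the same sort. Each $x\in V_{t+1}$ has a parent $x^-\in V_t$ and an event. A \emph{lineage} is an infinite path starting in $V_0$.
\end{definition}

A construction on flows is \emph{online} if its output up to time $t$ depends only on its input up to time $t$. We assume that vertices come with an enumeration, which is used to make all choices.

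\begin{prop}\label{p:pebble}
There are a number $M$, computable from $|P|$ and $D$, and an online construction that turns a flow $F$ into a flow $F'$ with at most $M$ vertices at each time, such that:
\begin{enumerate}
\item At each time, $F$ and $F'$ use the same sorts. For each edge of $F'$ there is an edge of $F$, at the same time, with the same two sorts and the same event.
\item If $F$ has no divergent lineage, then $F'$ has none.
\item If $F$ has an odd lineage, then $F'$ has one.
\end{enumerate}
\end{prop}

\begin{proof}
For each odd $e\le D$, run the procedure with $E=\{e\}$, and give each vertex $x$ a record $\rho_e(x)$ as follows. The roots get the initial record. Any other vertex $x$ makes the offer consisting of $\rho_e(x^-)$, the sort of $x$ and the event of $x$, and $\rho_e(x)$ is its destination. Choose a vertex $x_e$ whose offer is the final sponsor of the offer of $x$. Take $x_e=x$ if that offer is its own sponsor.

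We first form a larger flow $F^+$. Its vertices are the pairs $(x,0)$ and $(x,e)$, for $x$ in $F$ and odd $e$, and they have the sort of $x$. The vertices $(x,0)$ form a copy of $F$. The vertex $(x,e)$ has the event of $x_e$. Its parent is $(x_e^-,e)$ if this event is at most $e$, and $(x_e^-,0)$ otherwise.

\smallskip\noindent\textsc{Claim.} \emph{If $F$ has no divergent lineage, then $F^+$ has none.}

\smallskip\noindent\textsc{Proof of Claim.}
A divergent lineage cannot stay in the copy of $F$. So it eventually stays among the vertices $(x,e)$ for one $e$, and its type is smaller than $e$. By Proposition~\ref{p:height}(2), the height of $\rho_e(x)$ along it is eventually nondecreasing, and increases whenever $x_e\ne x$. These heights are integers at most $0$, so eventually $x_e=x$. A tail of the lineage then follows a lineage of $F$, with the same events, which is a contradiction. \hfill$\blacktriangleleft$

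\smallskip
Divide the vertices of $F^+$ at each time into \emph{classes}. The class of $(x,0)$ is given by $0$ and the sort of $x$. The class of $(x,e)$ is given by $e$ and $\rho_e(x)$. By Proposition~\ref{p:size} there are at most $M:=|P|+(d+1)L$ classes. They are the vertices of $F'$.

To define the edges, number the vertices of $F^+$ in order of appearance. For a vertex $z$ and a positive even $g$, consider the path from a root to $z$. Let $\tau_g(z)\in\omega^*$ list the last vertex on this path with an event larger than $g$ (or the root, if there is none), followed by all later vertices on the path with event $g$. The \emph{leader} of a class is a vertex in it for which $(\tau_{2d}(z),\dots,\tau_4(z),\tau_2(z))$ is lexicographically largest, each coordinate being ordered by $\prec$. In $F'$, a class has the event of its leader, and its parent is the class of the parent of its leader. This construction is online and satisfies (1).

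For (2), note that the words $\tau_g(z)$ and the empty word form a tree on $\omega$. An infinite branch of this tree yields a lineage of $F^+$ of type $g$. By the Claim there is no such branch, so $\prec$ well-orders the tree.

Suppose that a lineage of $F'$ has a positive even type $g$. If a vertex $z$ has an event at most $g$, then $(\tau_{2d},\dots,\tau_g)$ is no larger at $z$ than at $z^-$. It is strictly smaller if the event is $g$. It is also no larger at $z^-$ than at the leader of the class of $z^-$. So the leaders along the lineage give an infinite descent in a well-order, which is impossible.

For (3), a lineage of odd type $e$ gives a thread of that type in the procedure for $\{e\}$. Let $(Z_t)$ be the trap given by Proposition~\ref{p:trap}. For $r\in Z_{t+1}$, the edge of $F'$ into the class $(e,r)$ comes from a link into $r$. That link has an event at most $e$, so the edge starts at a class $(e,r')$ with $r'\in Z_t$. By K\H{o}nig's lemma some lineage of $F'$ runs through the trap, and it has type $e$.
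\end{proof}

\section{The separation game}\label{s:game}

We can now prove our main technical result.

\begin{thm}[Dichotomy]\label{t:dich}
Let $\bA$ and $\bB$ be disjunctive automata. At least one of the following holds.
\begin{enumerate}
\item For some $N$, no pointed model is accepted by both $\bA_N$ and $\bB$.
\item There are an alphabet $\Sigma$ and a continuous map from the trees on $\omega$ to $\Tr(\Sigma)$ that sends $\WF$ into $\|\bB\|_\Sigma$ and $\UB$ into $\|\bA\|_\Sigma$.
\end{enumerate}
\end{thm}

The two cases correspond to the two possible winners of a finite game. One player, Builder, produces a branch of a model, along with a run of $\bB$ and boundedly many runs of $\bA$. The other, Separator, uses pebbles to follow some of the runs of $\bA$.

\subsection{The rules}

Write $A$ and $B$ for the two sets of states. Let $L$ be the bound of Proposition~\ref{p:size} for the set of sorts $A\times\{0,\dots,d\}$. A \emph{copy} is an element $\gamma=(a,k,i)$ of
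\[
C:=A\times\{0,\dots,d\}\times\{1,\dots,L\}.
\]
It has state $a$, mode $k$ and sort $(a,k)$. The initial copy is $\gamma_I=(a_I,d,1)$. Let $M$ be the bound of Proposition~\ref{p:pebble} for flows with $C$ as their set of sorts.

\begin{definition}
A \emph{profile} $\pi$ consists of the following data:
\begin{itemize}
\item a set $\pi(*)\subseteq B$, and a set $\pi(\gamma)\subseteq A$ for each copy $\gamma$, all with at most one element;
\item whenever $\pi(\gamma)=\{a'\}$ and $\mu$ is a move from the mode of $\gamma$ to $a'$, with new mode $k'$, a copy $\pi(\gamma,\mu)$ of sort $(a',k')$.
\end{itemize}
\end{definition}

A position of the game $\mathcal G(\bA,\bB)$ consists of a set $\beta\subseteq B$ with at most one element, and a placement of some of the pebbles $1,\dots,M$ on copies. Initially $\beta=\{b_I\}$ and all pebbles lie on $\gamma_I$. A round has two steps.
\begin{enumerate}
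\item Builder picks $c\subseteq\X$ and a set $Y$ of profiles. There must be some $\xi\in\T Y$ such that
\begin{align*}
Y,\xi,(\pi\mapsto\pi(*))&\sat\Theta_{\bB}(b,c)&&\text{if }\beta=\{b\},\\
Y,\xi,(\pi\mapsto\pi(\gamma))&\sat\Theta_{\bA}(a,c)&&\text{for each pebbled copy }\gamma=(a,k,i).
\end{align*}
\item Separator picks $\pi\in Y$. If $\beta$ is nonempty it is replaced by $\pi(*)$. She then chooses a new placement of any subset of the pebbles. For each pebble she places, she names a \emph{parent} pebble, lying on a copy $\gamma$ in the old placement, and a move $\mu$ for which $\pi(\gamma,\mu)$ is defined. The pebble is put on $\pi(\gamma,\mu)$ and receives the event of $\mu$.
\end{enumerate}
A player who is stuck loses. In an infinite play the pebbles form a flow. Separator wins such a play if both of the following hold:
\begin{enumerate}
\item[(W1)] no lineage of pebbles is divergent;
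\item[(W2)] some lineage of pebbles is odd, or the sets $\beta$ are all nonempty and form a rejecting sequence of states of $\bB$.
\end{enumerate}
There are finitely many positions and moves. A nondeterministic parity automaton can guess a lineage and check its type, so the winning condition is $\omega$-regular.

\subsection{When Separator wins}

\begin{prop}\label{p:sep}
If Separator wins $\mathcal G(\bA,\bB)$, then case (1) of Theorem~\ref{t:dich} holds. A suitable bound can be computed from a finite-memory winning strategy.
\end{prop}

\begin{proof}
Fix such a strategy. Let $N$ be the number of triples consisting of a memory state, a position and a pebble.

In a play that follows the strategy, every finite path of pebbles is $N$-bounded. Otherwise some path has $N+1$ occurrences of a positive even event $f$, with no larger event between them. Two of these occurrences are followed by the same triple. Builder can repeat his moves between them forever, and Separator then repeats hers. This produces a lineage of type $f$, violating (W1).

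Put $N':=(N+2L+1)^D$, and suppose that both $\bA_{N'}$ and $\bB$ accept $(\bS,s_0)$. Fix winning strategies for $\exists$ in the $N'$-bounded game of $\bA$ and in the acceptance game of $\bB$. We show how Builder defeats Separator's strategy.

He runs the procedure of Section~\ref{s:routing}, with sorts $A\times\{0,\dots,d\}$, levels $E=\{1,\dots,D\}$ and initial sort $(a_I,d)$. At time $t$ he maintains:
\begin{itemize}
\item a point $s_t$ of $\bS$;
\item if $\beta=\{b\}$, a partial match for $\bB$ that ends in $(b,s_t)$ and follows $\exists$'s strategy;
\item an injective, sort-preserving assignment of copies to the records in $R_t$;
\item for each $r\in R_t$ of sort $(a,k)$, a \emph{history}. This is a partial match of the $N'$-bounded game that ends in $(a,s_t)$ in mode $k$, follows $\exists$'s strategy, and has the events of a path of links from $R_0$ to $r$.
\end{itemize}
He also ensures that every path of pebbles follows a thread, through the copies assigned to its records. In particular, each pebbled copy belongs to a record. At time $0$ he assigns $\gamma_I$ to the initial record.

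In round $t$, the strategies of $\exists$ supply a marking for the match of $\bB$, if $\beta\neq\varnothing$, and a marking for each history. By Proposition~\ref{p:joint} there is a single cover $g:(S',\xi')\to(S,\sigma(s_t))$ with corresponding markings $m'_*$ and $m'_r$ as in~\eqref{e:div}. If $\beta=\varnothing$, let $m'_*$ be the empty marking.

For each $s'\in S'$, Builder considers the following input for round $t$ of the procedure. Let $r\in R_t$ with $m'_r(s')=\{a'\}$, and take a move from the mode of $r$ to $a'$, with new mode $k'$ and event $e$. The input contains the offer $(r,(a',k'),e)$, unless $e$ is positive and even and $n_e(r)=N$. By Proposition~\ref{p:size} he can assign distinct copies to the resulting records.

This defines a profile $\pi_{s'}$. Put $\pi_{s'}(*)=m'_*(s')$. If $\gamma$ is the copy of $r$, put $\pi_{s'}(\gamma)=m'_r(s')$, and let $\pi_{s'}(\gamma,\mu)$ be the copy of the destination of the offer for $\mu$. If that offer was omitted, take any copy of the correct sort. For all other $\gamma$ put $\pi_{s'}(\gamma)=\varnothing$.

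Builder plays $c=V(s_t)$ and $Y=\{\pi_{s'}\mid s'\in S'\}$. This is legal by~\eqref{e:inv}, with $\xi=\T(s'\mapsto\pi_{s'})(\xi')$. When Separator picks $\pi$, he picks $s'$ with $\pi_{s'}=\pi$. He sets $s_{t+1}=g(s')$ and adopts the round of the procedure that belongs to $s'$. If $\beta$ remains nonempty, the match for $\bB$ extends by~\eqref{e:div}.

For each new record he chooses one link into it. He extends the history of the source of that link by the move of the sponsoring offer. By~\eqref{e:div} this is a possible choice for $\forall$, provided that the events remain $N'$-bounded. To see that they do, note that the omitted offers keep all numbers $n_f$ at most $N$. So all heights lie between $-2L$ and $N$, and each $h_f$ takes at most $N'$ values. For positive even $f$, consider a path of links with no event larger than $f$. By Proposition~\ref{p:height}(2), $h_f$ is nondecreasing along it and increases at each event $f$. Hence it has at most $N'$ events $f$.

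Finally, paths of pebbles are $N$-bounded. By Proposition~\ref{p:height}(1), Separator therefore never uses a move whose offer was omitted. So paths of pebbles continue to follow threads.

Builder is never stuck. As Separator's strategy is winning, the play is infinite and satisfies (W2). If the sets $\beta$ are all nonempty, they follow a winning strategy for $\exists$ and are not rejecting. So some lineage of pebbles is odd. It follows a thread, so Proposition~\ref{p:trap} gives a trap. By K\H{o}nig's lemma, the links chosen by Builder contain an infinite path through this trap. The histories along this path form an infinite match of the $N'$-bounded game that follows $\exists$'s winning strategy and has odd events. This is a contradiction.
\end{proof}

\subsection{When Builder wins}

\begin{prop}\label{p:build}
If Builder wins $\mathcal G(\bA,\bB)$, then case (2) of Theorem~\ref{t:dich} holds.
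\end{prop}

\begin{proof}
Fix a winning strategy for Builder. For each position and each legal move $(c,Y)$, fix one witness $\xi$. The triples $(c,Y,\xi)$ form a finite alphabet $\Sigma$.

Given a tree $U$ on $\omega$, we construct a $\Sigma$-tree $t_U$ from the root down. Each node carries a partial play that follows Builder's strategy. Its letter is his next move $(c,Y,\xi)$, and its children correspond to Separator's possible choices $\pi\in Y$. It remains to say how she places the pebbles.

For this purpose each node also carries a finite set of \emph{passengers} $(u,j,\gamma)$, where $u\in U$, $j\in\omega$ and $\gamma\in C$. The root has the single passenger $(\epsilon,0,\gamma_I)$. A passenger $(u,j,\gamma)$ has no successor at the child $\pi$ if $\pi(\gamma)=\varnothing$. If $\pi(\gamma)=\{a'\}$, let $\mu$ be the forced or waiting move from the mode of $\gamma$ to $a'$.
\begin{itemize}
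\item If no descent is available, the only successor is $(u,j,\pi(\gamma,\mu))$.
\item If a descent $\mu'$ is available, one successor is $(u,j+1,\pi(\gamma,\mu))$. If $uj\in U$, there is a second successor $(uj,0,\pi(\gamma,\mu'))$.
\end{itemize}
Each successor receives the event of the move that produced it.

Along any branch the passengers form a flow $F$, with copies as sorts. Separator places her pebbles according to the flow $F'$ of Proposition~\ref{p:pebble}. This is well defined on the tree because that construction is online. By part (1) of that proposition her moves are legal, and the copy of every passenger is pebbled.

The letters of $t_U$ up to a given depth depend on the membership in $U$ of only finitely many words. So $U\mapsto t_U$ is continuous. Every infinite branch of $t_U$ carries a play won by Builder. Note also that a lineage of passengers with infinitely many descents traces an infinite branch of $U$.

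Suppose that $U\in\WF$. In the acceptance game of $\bB$ on $t_U$, let $\exists$ mark each child $\pi$ of the current node with $\pi(*)$, and mark nothing else. This is legal by the rules of $\mathcal G(\bA,\bB)$ and~\eqref{e:inv}. An infinite match follows a branch, and its states are given by the sets $\beta$. No lineage of passengers on this branch is divergent, so (W1) holds by Proposition~\ref{p:pebble}(2). Since Builder wins the play, (W2) fails and the match is not rejecting. So $\bB$ accepts $t_U$.

Suppose that $U\in\UB$, with infinite branch $z$. In the acceptance game of $\bA$ on $t_U$, the player $\exists$ follows one \emph{distinguished} passenger, starting with the one at the root. When this passenger is $(u,j,\gamma)$, she marks each child $\pi$ with $\pi(\gamma)$. This is legal because $\gamma$ is pebbled. After $\forall$ has chosen a child, she passes to the descending successor if a descent is available and $uj$ is a prefix of $z$. Otherwise she passes to the forced or waiting successor.

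The distinguished passenger always has $u$ a prefix of $z$ and $j\le z(|u|)$. It can therefore decline only finitely many available descents before taking one.

Assume that some infinite match that follows this strategy is rejecting. By Proposition~\ref{p:modes}(2), the distinguished lineage on the corresponding branch is odd. Any other lineage on that branch leaves the distinguished one at some step. There it either descends to a word that is not a prefix of $z$, or passes over the child of $u$ that lies on $z$. In both cases it cannot trace $z$. Since $z$ is the only infinite branch of $U$, that lineage has only finitely many descents.

Thus $F$ has an odd lineage and no divergent lineage. By Proposition~\ref{p:pebble}, both (W1) and (W2) hold, although Builder wins the play. This contradiction shows that $\bA$ accepts $t_U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dich}]
By the B\"uchi--Landweber theorem, one of the players has a finite-memory winning strategy in $\mathcal G(\bA,\bB)$. Apply Proposition~\ref{p:sep} or Proposition~\ref{p:build}.
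\end{proof}

\section{The gap theorem}\label{s:gap}

\begin{thm}[Gap]\label{t:gap}
Suppose that $\Lambda$ has a disjunctive basis. The following are equivalent for a formula $\varphi$ of the coalgebraic $\mu$-calculus over $\Lambda$:
\begin{enumerate}
\item $\|\varphi\|_\Sigma$ is Borel for every alphabet $\Sigma$;
\item $\|\varphi\|_\Sigma$ is Borel of finite rank for every alphabet $\Sigma$;
\item $\varphi$ is equivalent, on all models, to a weak automaton.
\end{enumerate}
\end{thm}

\begin{proof}
That (2) implies (1) is trivial. That (3) implies (2) is the usual induction over the strongly connected components of a weak automaton, which we recall.

The languages of the states in a component form a greatest or a least fixpoint, according to the parity of the component. The languages of the states in lower components serve as parameters. Every node of a $\Sigma$-tree has finitely many children, so this fixpoint is reached after $\omega$ steps. Each finite approximant is a finite Boolean combination of clopen sets and of conditions saying that the subtree at a given node belongs to a parameter. So each component raises the Borel rank by a finite amount.

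Now assume (1). By Fact~\ref{f:sim} there are disjunctive automata $\bA$ for $\neg\varphi$ and $\bB$ for $\varphi$. Case (2) of Theorem~\ref{t:dich} cannot hold, since the preimage of $\|\varphi\|_\Sigma$ would be a Borel set contradicting Fact~\ref{f:insep}. So some $\bA_N$ accepts no model of $\varphi$. By Proposition~\ref{p:bounded} it accepts all models of $\neg\varphi$, and it is therefore a co-B\"uchi automaton for $\neg\varphi$.

Complementing $\bA_N$ and applying Fact~\ref{f:sim}, we obtain a disjunctive B\"uchi automaton $\bB'$ for $\varphi$. Apply Theorem~\ref{t:dich} a second time, with $\bB'$ in the role of $\bA$ and $\bA$ in the role of $\bB$. Case (2) is again excluded by Fact~\ref{f:insep}. So some $\bB'_{N'}$ is equivalent to $\varphi$, and it is weak by Proposition~\ref{p:bounded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $\T S=S\times S$, with one modality $\bigcirc_i$ for each of the two successors. The finite disjunctions of the formulas $\top$, $\bigcirc_0a$, $\bigcirc_1a$ and $\bigcirc_0a\wedge\bigcirc_1b$ form a disjunctive basis, as an instance of the product construction in~\cite[Section~7]{EV19}. After duplicating letters if necessary, we may assume that trees are labelled by $\Pow\X$.

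Automata for this signature are alternating parity tree automata. They recognize exactly the regular languages~\cite{Rab69,MS95}, and the weak ones recognize exactly the weakly definable languages~\cite{Rab70,MSS86}. Let $\varphi$ define $\mathcal L$.

For every alphabet $\Sigma$, unfolding a $\Sigma$-tree into a labelled binary tree is continuous, and $\|\varphi\|_\Sigma$ is the preimage of $\mathcal L$ under this map. The binary trees are themselves the $\Sigma$-trees for the letters $(c,\{0,1\},(0,1))$. So the three conditions of Theorem~\ref{t:main} are equivalent to those of Theorem~\ref{t:gap}.

For decidability, note that each set $\T Y$ is finite. We can therefore compute Builder's legal moves and solve the games. Follow the proof of Theorem~\ref{t:gap}. Solve $\mathcal G(\bA,\bB)$, and if Separator wins, compute $\bB'$ and solve $\mathcal G(\bB',\bA)$. If Builder wins either game, then $\mathcal L$ is not Borel, by Proposition~\ref{p:build} and Fact~\ref{f:insep}. Otherwise we obtain a weak automaton for $\mathcal L$.
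\end{proof}

\begin{remark}
The standard and the graded modal $\mu$-calculus have disjunctive bases~\cite[Section~3]{EV19}. Theorem~\ref{t:gap} thus gives a topological characterization of the formulas of these logics that are equivalent to weak automata, the automata counterpart of alternation-free formulas.
\end{remark}

We end with three questions that our proof does not answer. First, Theorem~\ref{t:dich} shows that two regular languages that are separated by a Borel set are separated by the language of a co-B\"uchi automaton. We do not know whether they are always separated by a weakly definable language. Second, we have not determined the exact Borel rank of a weakly definable language. Third, the bound of Proposition~\ref{p:size} is a tower of exponentials whose height grows with the number of priorities, and we leave the complexity of the decision problem open.

\begin{thebibliography}{99}

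\bibitem{Boj15} M.~Boja\'nczyk. Star height via games. In \emph{LICS}, 2015.

\bibitem{BL69} J.~R.~B\"uchi and L.~H.~Landweber. Solving sequential conditions by finite-state strategies. \emph{Trans. Amer. Math. Soc.} 138, 1969.

\bibitem{CMS17} F.~Cavallari, H.~Michalewski and M.~Skrzypczak. A characterisation of $\Pi^0_2$ regular tree languages. In \emph{MFCS}, 2017.

\bibitem{CKLV13} T.~Colcombet, D.~Kuperberg, C.~L\"oding and M.~Vanden Boom. Deciding the weak definability of B\"uchi definable tree languages. In \emph{CSL}, 2013.

\bibitem{CL08} T.~Colcombet and C.~L\"oding. The non-deterministic Mostowski hierarchy and distance-parity automata. In \emph{ICALP}, 2008.

\bibitem{EV19} S.~Enqvist and Y.~Venema. Disjunctive bases: normal forms and model theory for modal logics. \emph{Log. Methods Comput. Sci.} 15(1:30), 2019. Corrected version, arXiv:1710.10706.

\bibitem{FMS16} A.~Facchini, F.~Murlak and M.~Skrzypczak. Index problems for game automata. \emph{ACM Trans. Comput. Log.} 17(4), 2016.

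\bibitem{FHKS15} N.~Fijalkow, F.~Horn, D.~Kuperberg and M.~Skrzypczak. Trading bounds for memory in games with counters. In \emph{ICALP}, 2015.

\bibitem{FLV10} G.~Fontaine, R.~Leal and Y.~Venema. Automata for coalgebras: an approach using predicate liftings. In \emph{ICALP}, 2010.

\bibitem{JW95} D.~Janin and I.~Walukiewicz. Automata for the modal $\mu$-calculus and related results. In \emph{MFCS}, 1995.

\bibitem{Kec95} A.~S.~Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{MH84} S.~Miyano and T.~Hayashi. Alternating finite automata on $\omega$-words. \emph{Theoret. Comput. Sci.} 32, 1984.

\bibitem{MSS86} D.~E.~Muller, A.~Saoudi and P.~E.~Schupp. Alternating automata, the weak monadic theory of the tree, and its complexity. In \emph{ICALP}, 1986.

\bibitem{MS95} D.~E.~Muller and P.~E.~Schupp. Simulating alternating tree automata by nondeterministic automata. \emph{Theoret. Comput. Sci.} 141, 1995.

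\bibitem{NPS26} D.~Niwi\'nski, P.~Parys and M.~Skrzypczak. A dichotomy theorem for ordinal ranks in MSO. \emph{Log. Methods Comput. Sci.} 22(3:8), 2026. arXiv:2501.05385.

\bibitem{NW03} D.~Niwi\'nski and I.~Walukiewicz. A gap property of deterministic tree languages. \emph{Theoret. Comput. Sci.} 303, 2003.

\bibitem{Rab69} M.~O.~Rabin. Decidability of second-order theories and automata on infinite trees. \emph{Trans. Amer. Math. Soc.} 141, 1969.

\bibitem{Rab70} M.~O.~Rabin. Weakly definable relations and special automata. In \emph{Mathematical Logic and Foundations of Set Theory}. North-Holland, 1970.

\bibitem{Saf88} S.~Safra. On the complexity of $\omega$-automata. In \emph{FOCS}, 1988.

\bibitem{SW16} M.~Skrzypczak and I.~Walukiewicz. Deciding the topological complexity of B\"uchi languages. In \emph{ICALP}, 2016.

\bibitem{Sku93} J.~Skurczy\'nski. The Borel hierarchy is infinite in the class of regular sets of trees. \emph{Theoret. Comput. Sci.} 112, 1993.

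\end{thebibliography}

\end{document}
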